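\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\newcommand{\Rm}{\mathrm{Rm}}

\title[Exotic 4-manifolds with uniformly contractible balls]{Infinitely many exotic 4-manifolds with uniformly contractible balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}We show that the diffeomorphism finiteness theorem of Grove-Petersen-Wu and Greene-Petersen, for manifolds with a given contractibility function and bounded volume, is false in dimension four. It fails on the topological $K3$ surface even for linear contractibility, Ahlfors regular volume, and curvature bounded in weak $L^2$. We also show that all smooth structures of any given closed 4-manifold carry metrics with a common contractibility function and a common volume bound.
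\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A uniform way of contracting small metric balls is a strong restriction on a Riemannian manifold. A continuous function $\rho:[0,R)\to[0,\infty)$ with $\rho(0)=0$ and $\rho(r)\geq r$ is called a \emph{contractibility function} for $M$ if every open ball $B(x,r)$ with $0<r<R$ is null-homotopic in $B(x,\rho(r))$. Let $\mathcal{M}^n(\rho,V)$ be the class of closed connected Riemannian $n$-manifolds with contractibility function $\rho$ and volume at most $V$. Greene-Petersen~\cite{GP} proved that this class is Gromov-Hausdorff precompact. By the work of Grove-Petersen-Wu~\cite{GPW} and Ferry~\cite{Fe}, it therefore contains only finitely many diffeomorphism types when $n\geq 5$. This generalizes Cheeger's finiteness theorem~\cite{Ch}.

For $n=4$ these methods give no information on smooth structures. The mere existence of infinite exotic (i.e.\ homeomorphic but pairwise non-diffeomorphic) families does not decide the matter, since geometric bounds often exclude such families. Indeed, for 4-manifolds with diameter bounded above and volume bounded below, Cheeger-Naber~\cite{CN} proved diffeomorphism finiteness under a two-sided Ricci bound, and Pro-Wilhelm~\cite{PW} proved it under a lower sectional curvature bound. The latter class has a common contractibility function, and was a principal application of \cite{GPW}. This leaves the question whether the general theorem also extends to dimension four.\smallskip

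We answer this question negatively, under much stronger hypotheses. For $K\geq 1$, call a closed connected Riemannian 4-manifold $M$ \emph{$K$-regular} if its diameter and volume are at most $K$ and the following hold.
\begin{itemize}
\item[(R1)] $B(x,r)$ is null-homotopic in $B(x,Kr)$, for all $x\in M$ and $0<r\leq 1/K$.
\item[(R2)] $K^{-1}r^4\leq \vol B(x,r)\leq Kr^4$, for all $x\in M$ and $0<r\leq 1/K$.
\item[(R3)] There is a point $p\in M$ such that $|\Rm|(x)\leq K\,d(x,p)^{-2}$ and $\inj(x)\geq d(x,p)/K$, for all $x\neq p$.
\end{itemize}
Here $\Rm$ is the curvature tensor and $\inj$ is the injectivity radius. These conditions imply $\vol\{|\Rm|>\lambda\}\leq K^7\lambda^{-2}$ for all $\lambda>0$. Thus the curvature is bounded in weak $L^2$, and hence in $L^q$ for every $q<2$.

\begin{theorem}\label{thm:main}
$(1)$ There exists $K$ such that infinitely many pairwise non-diffeomorphic smooth 4-manifolds homeomorphic to the $K3$ surface admit $K$-regular metrics. The same holds for the homeomorphism type of each elliptic surface $E(n)$ $(n\geq 1)$.\smallskip\\
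$(2)$ There is no $K$ such that every smooth 4-manifold homeomorphic to the $K3$ surface admits a $K$-regular metric.
\end{theorem}

Part (1) disproves the finiteness statement for $\mathcal{M}^4(\rho,V)$, with $\rho$ linear. Part (2) says that $K$-regularity still restricts the smooth structure. If we may choose $\rho$ freely, then no restriction remains, even for metrics converging to a smooth limit without loss of volume.

\begin{theorem}\label{thm:all}
Let $(M,g)$ be a closed connected Riemannian 4-manifold, and let $N_1,N_2,\dots$ be any smooth manifolds homeomorphic to $M$. Then there are Riemannian metrics $h_j$ on $N_j$ with a common contractibility function, such that $(N_j,h_j)\to (M,g)$ in the Gromov-Hausdorff sense and $\vol(N_j,h_j)\to\vol(M,g)$. In particular, a single class $\mathcal{M}^4(\rho,V)$ contains every diffeomorphism type homeomorphic to $M$.
\end{theorem}

The smooth manifolds in Theorem~\ref{thm:main}.(1) are Gompf's~\cite{Go}. They are obtained by regluing one contractible piece by the powers of a single diffeomorphism $f$. Our point is that $f^k$ can be carried out at a cost independent of $k$, by applying $f$ once at each of $k$ successive scales. Repeating a fixed topological pattern at all scales is Semmes' method~\cite{Se} for building spaces with (R1) and (R2), and cones with varying cross-sections are familiar in Ricci geometry (cf.\ \cite{CoN}). Theorem~\ref{thm:all} refines the approximation theorem of Ferry-Okun~\cite{FO}, which controls distances; the new part is the control of volume.

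\section{Construction}\label{sec:construction}
We use the following result. Its proof identifies the twists below with logarithmic transforms along one torus, and distinguishes them using Fintushel-Stern knot surgery.

\begin{theorem}[Gompf {\cite[Theorem 1.2 and Section 2]{Go}}]\label{thm:gompf}
For each $n\geq 1$, there are a compact contractible smooth 4-manifold $C\subset E(n)$ and a diffeomorphism $f:\partial C\to\partial C$ with the following property. The manifolds obtained by removing $C$ from $E(n)$ and regluing it by $f^k$ $(k\in\mathbb{Z})$ are homeomorphic to $E(n)$ and pairwise non-diffeomorphic.
\end{theorem}

In this section and the next, $X$ is any closed connected smooth 4-manifold, $C\subset X$ is any compact contractible smooth submanifold of codimension zero, and $f$ is any self-diffeomorphism of $Y=\partial C$. Put $W=X-\operatorname{int}C$. Note that $Y$ is a homology sphere, so $Y$ and $W$ are connected.

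Fix a Riemannian metric $q$ on $Y$, and a smooth function $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Define metrics $q_t$ $(t\in\mathbb{R})$ on $Y$ by
\begin{equation*}
q_t=(1-\chi(t))\,q+\chi(t)\,f^*q\quad (0\leq t\leq 1),\qquad q_{t+1}=f^*q_t .
\end{equation*}
This family is smooth in $t$, and $q_t=(f^j)^*q$ for $t$ near an integer $j$. Since $(Y,q_{t+1})$ is isometric to $(Y,q_t)$, the diameters and volumes of these metrics are bounded independently of $t$. On $\mathbb{R}\times Y$ consider the metric and the diffeomorphism
\begin{equation*}
\bar g=e^{-2t}(dt^2+q_t),\qquad \sigma(t,y)=(t-1,f(y)).
\end{equation*}
They satisfy
\begin{equation}\label{eq:similar}
\sigma^*\bar g=e^2\,\bar g .
\end{equation}

Next fix metrics $g_W$ on $W$ and $g_C$ on $C$ which have the form $du^2+u^2q$ on collars of the boundaries. Here the collar coordinate $u$ runs over $[1,\frac32)$ for $W$ and over $(\frac12,1]$ for $C$. For $k\geq 3$, put
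\begin{equation*}
X_k=W\,\cup\,\big([0,k]\times Y\big)\,\cup\, C,
\end{equation*}
where $(0,y)$ is identified with $y\in\partial W$, and $(k,y)$ with $f^k(y)\in\partial C$. Thus $X_k$ is diffeomorphic to the result of regluing $C$ by $f^k$. We call $[0,k]\times Y$ the neck. Define a metric $g_k$ and a function $s$ on $X_k$ by
\begin{equation*}
g_k=\left\{
\begin{array}{ll}
g_W&\text{on $W$},\\
\bar g&\text{on the neck},\\
e^{-2k}g_C&\text{on $C$},
\end{array}\right.
\qquad
s=\left\{
\begin{array}{ll}
1&\text{on $W$},\\
e^{-t}&\text{on the neck},\\
e^{-k}&\text{on $C$}.
\end{array}\right.
\end{equation*}
Near $t=0$ we have $\bar g=du^2+u^2q$ with $u=e^{-t}$. Near $t=k$ we have $\bar g=e^{-2k}(du^2+u^2(f^k)^*q)$ with $u=e^{k-t}$. Hence $g_k$ is smooth. On the neck $g_k=ds^2+s^2q_t$, so $s$ is $1$-Lipschitz on $X_k$.

\section{Estimating metric balls}\label{sec:estimates}
In this section all constants are independent of $k$. We first treat balls which are small compared with $s$.

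\begin{lemma}\label{lem:small}
There are constants $0<c\leq\frac12$ and $A\geq 1$ such that, for all $k\geq 3$ and $x\in X_k$, the following hold.\smallskip\\
$(1)$ $|\Rm|(x)\leq A\,s(x)^{-2}$ and $\inj(x)\geq c\,s(x)$.\smallskip\\
$(2)$ $A^{-1}r^4\leq\vol B(x,r)\leq Ar^4$ for $0<r\leq c\,s(x)$.
\end{lemma}
\begin{proof}
Extend $t$ to $X_k$ by $t=-\log s$. Since $s$ is $1$-Lipschitz, we have $|t-t(x)|\leq\log 2<1$ on the closure of $B(x,s(x)/2)$. Let $j$ be the integer in $[0,k-3]$ nearest to $\lfloor t(x)\rfloor-1$. Let $U\subset X_k$ be the open set consisting of $(j,j+3)\times Y$, together with $W$ if $j=0$, and together with $C$ if $j=k-3$. If $j>0$ then $j\leq t(x)-1$, and if $j<k-3$ then $j+3>t(x)+1$. Therefore the closure of $B(x,s(x)/2)$ lies in $U$.

Define an open embedding $\Phi:U\to X_3$ to be $\sigma^j$ on the neck, and the identity on $W$ or $C$ when these are present. This respects the gluing along $\partial C$, because for $j=k-3$ the point $\sigma^j(k,y)=(3,f^{k-3}(y))$ is identified with $f^k(y)\in\partial C$ in $X_3$. By \eqref{eq:similar} we have $\Phi^*g_3=e^{2j}g_k$. Hence, for $r\leq s(x)/2$, the map $\Phi$ is a homothety from $B(x,r)$ onto the ball $B(\Phi(x),e^jr)$ of $X_3$. Note also that $e^js(x)\leq 1$.

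Now $(X_3,g_3)$ is a single closed manifold. Choose $0<c\leq\frac12$ smaller than its injectivity radius. Choose $A$ so that $|\Rm|\leq A$ on $X_3$, and so that the inequalities in (2) hold for all balls of $X_3$ of radius at most $c$. Both claims follow by rescaling.
\end{proof}

Larger balls will be compared with the sets $D_a=\{x\in X_k\mid s(x)\leq a\}$.

\begin{lemma}\label{lem:large}
After increasing $A$, we have $\diam D_a\leq Aa$ and $\vol D_a\leq Aa^4$ for $e^{-k}\leq a\leq 1$. Furthermore, $D_a$ is contractible for $e^{-k}\leq a<1$.
\end{lemma}
\begin{proof}
For $a<1$, the set $D_a$ is $C$ with an external collar attached, so it is contractible. Each of its points is joined to $\partial D_a$ by a path of length at most $e^{-k}\diam(C,g_C)+a$, and $\partial D_a$ has diameter at most $a\sup_t\diam(Y,q_t)$. Moreover,
\begin{equation*}
\vol D_a\leq e^{-4k}\vol(C,g_C)+\sup_t\vol(Y,q_t)\int_0^a s^3\,ds .
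\end{equation*}
As $e^{-k}\leq a$, we get both bounds. For $a=1$ we have $D_1=X_k$, and it suffices to add the diameter and the volume of $(W,g_W)$ to these estimates.
\end{proof}

\begin{proposition}\label{prop:regular}
There exists $K$ such that $(X_k,g_k)$ is $K$-regular for every $k\geq 3$.
\end{proposition}
\begin{proof}
We check that each condition holds once $K$ is large in terms of $A$ and $c$. The diameter and the volume are at most $A$, by Lemma~\ref{lem:large} with $a=1$.

Fix $p\in C$. For any $x$, both $x$ and $p$ lie in $D_{s(x)}$, so $d(x,p)\leq A\,s(x)$. Lemma~\ref{lem:small}.(1) now gives (R3).

Let $0<r\leq 1/K$, where $K>1+1/c$. If $r\leq c\,s(x)$, then $B(x,r)$ is contractible and has volume at most $Ar^4$, by Lemma~\ref{lem:small}. If $r>c\,s(x)$, put $a=(1+1/c)r$. Then $s(x)+r<a<1$, and thus
\begin{equation*}
B(x,r)\subset D_a\subset B(x,2Aa).
\end{equation*}
The middle set is contractible and has volume at most $Aa^4$. This gives (R1) and the upper bound in (R2).

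For the lower bound, put $b=r/(2A)$. We claim that there is a point $x'$ with $s(x')\geq b$ and $d(x,x')\leq r/2$. If $s(x)\geq b$, take $x'=x$. Otherwise $e^{-k}<b<1$, and we take any $x'$ with $s(x')=b$; then $x,x'\in D_b$, so $d(x,x')\leq Ab=r/2$. In both cases $B(x',cb)\subset B(x,r)$, and Lemma~\ref{lem:small}.(2) yields
\begin{equation*}
\vol B(x,r)\geq A^{-1}\Big(\frac{c}{2A}\Big)^4r^4 .\qedhere
\end{equation*}
\end{proof}

Apply this proposition to the pair $(C,f)$ of Theorem~\ref{thm:gompf}. Since $E(2)$ is the $K3$ surface, the resulting corollary proves Theorem~\ref{thm:main}.(1).

\begin{corollary}\label{cor:infinite}
For each $n\geq 1$, there exists $K$ such that the manifolds $(X_k,g_k)$ $(k\geq 3)$ constructed from $E(n)$ are $K$-regular, homeomorphic to $E(n)$, and pairwise non-diffeomorphic. In particular, $\mathcal{M}^4(\rho,K)$ contains infinitely many diffeomorphism types, where $\rho(r)=Kr$ on $[0,1/K)$.
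\end{corollary}

\section{Excluding smooth structures}\label{sec:genus}
We now prove Theorem~\ref{thm:main}.(2). We show that a sequence of $K$-regular manifolds has a subsequence whose second homology is carried by one fixed compact manifold. The genus argument which then finishes the proof is of the kind used by Tange~\cite{Ta} and Yasui~\cite{Ya} to show that certain exotic families do not come from twisting a fixed submanifold.

We need two standard facts. The first is the local form of Cheeger's finiteness theorem (cf.\ \cite{An}, \cite[Section 8]{CN}). Let $M_j$ be closed Riemannian 4-manifolds of bounded volume, and let $\Omega_j\subset M_j$ be subsets. Suppose that, for some fixed $\delta>0$, we have $|\Rm|\leq\delta^{-2}$ and $\inj\geq\delta$ on the $\delta$-neighborhood of $\Omega_j$. Then, after passing to a subsequence, there are a compact smooth 4-manifold $Z$ (possibly disconnected, with boundary) and smooth embeddings $\iota_j:Z\to M_j$ whose images contain $\Omega_j$.

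The second is the adjunction inequality (\cite{KM}, \cite{OS}; see \cite[Theorem 2.4.8]{GS}). Let $M$ be a closed simply connected oriented 4-manifold of Seiberg-Witten simple type with $b_2^+>1$, and let $\kappa$ be a basic class. Then every closed connected oriented smoothly embedded surface $\Sigma$ of genus $g(\Sigma)>0$ satisfies
\begin{equation}\label{eq:adjunction}
|\langle\kappa,[\Sigma]\rangle|+[\Sigma]\cdot[\Sigma]\leq 2g(\Sigma)-2 .
\end{equation}

\begin{lemma}\label{lem:carrier}
Let $M_j$ be a sequence of oriented $K$-regular 4-manifolds. After passing to a subsequence, there are a compact smooth 4-manifold $Z$ and smooth embeddings $\iota_j:Z\to M_j$ which induce surjections $H_2(Z;\mathbb{Z})\to H_2(M_j;\mathbb{Z})$.
\end{lemma}
\begin{proof}
Let $p_j\in M_j$ be as in (R3). The first fact applies to $\Omega_j=M_j-B(p_j,1/(2K))$, and gives $Z$ and $\iota_j$. The compact manifold $Q_j=M_j-\iota_j(\operatorname{int}Z)$ lies in $B(p_j,1/K)$, so its inclusion into $M_j$ is null-homotopic by (R1). Consider the exact sequence
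\begin{equation*}
H_2(\iota_j(Z))\longrightarrow H_2(M_j)\longrightarrow H_2(M_j,\iota_j(Z))\cong H_2(Q_j,\partial Q_j).
\end{equation*}
Poincar\'e duality identifies the second map with the restriction $H^2(M_j)\to H^2(Q_j)$, which is zero. Hence the first map is onto.
\end{proof}

For odd $m\geq 1$, let $E(2)_m$ be the elliptic surface obtained from $E(2)$ by a logarithmic transform of multiplicity $m$. It is homeomorphic to the $K3$ surface and has simple type. Its canonical class is a basic class, and is Poincar\'e dual to $(m-1)F_m$, where $F_m\neq 0$ is the homology class of the reduced multiple fiber (see \cite[Chapter 3]{GS}). Thus the following gives Theorem~\ref{thm:main}.(2).

\begin{corollary}
For each $K$, only finitely many of the manifolds $E(2)_m$ $(m$ odd$)$ admit $K$-regular metrics.
\end{corollary}
\begin{proof}
Otherwise, apply Lemma~\ref{lem:carrier} to $M_j=E(2)_{m_j}$ with $m_j\to\infty$. Orient $Z$, and choose closed connected oriented surfaces $\Sigma_1,\dots,\Sigma_l\subset\operatorname{int}Z$ of positive genus whose classes generate $H_2(Z;\mathbb{Z})$. By \eqref{eq:adjunction},
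\begin{equation*}
(m_j-1)\,\big|F_{m_j}\cdot[\iota_j(\Sigma_i)]\big|\leq 2g(\Sigma_i)-2+\big|[\Sigma_i]\cdot[\Sigma_i]\big| .
\end{equation*}
The right side does not depend on $j$. So, for large $j$, the class $F_{m_j}$ is orthogonal to a generating set of $H_2(M_j;\mathbb{Z})$. Since the intersection form is unimodular, this contradicts $F_{m_j}\neq 0$.
\end{proof}

\section{Alternative construction}\label{sec:all}
Here we prove Theorem~\ref{thm:all}. This gives a second family of counterexamples, which uses no contractible submanifold and applies to every closed 4-manifold with infinitely many smooth structures. In exchange, we get no control on the rate at which $\rho(r)$ tends to zero.

Let $(M,g)$ be a closed connected Riemannian 4-manifold with distance function $d$, and let $\varphi:N\to M$ be a homeomorphism from a smooth manifold. For a smooth map $F:N\to M$, let $V(F)$ be the volume of the possibly degenerate metric $F^*g$, that is, the integral of the absolute Jacobian of $F$. Let $d_F(x,y)$ be the infimum of the lengths of $F\circ\gamma$, over piecewise smooth paths $\gamma$ from $x$ to $y$. Then $d_F$ is a continuous pseudometric on $N$, and $d_F(x,y)\geq d(F(x),F(y))$. We first control the volume.

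\begin{lemma}\label{lem:volume}
For any $\eta>0$, there is a smooth map $F:N\to M$ such that $d(F(x),\varphi(x))<\eta$ for all $x$, and $|V(F)-\vol(M,g)|<\eta$.
\end{lemma}
\begin{proof}
Take a smooth triangulation of $M$ with simplices of diameter less than $\eta/4$. Let $z_i$ be the barycenters of the 4-simplices $\Delta_i$, and put $x_i=\varphi^{-1}(z_i)$. Choose a closed coordinate ball $B_i$ centered at $x_i$ with $\varphi(B_i)\subset\operatorname{int}\Delta_i$. Since $\varphi$ is a homeomorphism, the map $\varphi:\partial B_i\to\operatorname{int}\Delta_i-\{z_i\}\simeq S^3$ has degree $\pm1$. It is thus homotopic to the restriction of an affine embedding $B_i\to\operatorname{int}\Delta_i$ which sends $x_i$ to $z_i$. We can therefore redefine $\varphi$ on $\operatorname{int}B_i$, with values in $\operatorname{int}\Delta_i$, so that the new continuous map is a diffeomorphism near $x_i$ and $x_i$ is the only preimage of $z_i$. Approximate this map by a smooth map $G$ which agrees with it near each $x_i$. If the approximation is close enough, then $G$ is within $\eta/2$ of $\varphi$, and still $G^{-1}(z_i)=\{x_i\}$. By compactness, there is a small homothetic copy $\Delta_i'\subset\Delta_i$ centered at $z_i$, each point of which has exactly one preimage under $G$.

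Define a Lipschitz map $P:M\to M$ by dilating each $\Delta_i'$ onto $\Delta_i$, and projecting $\Delta_i-\Delta_i'$ radially onto $\partial\Delta_i$. Then $P\circ G$ is within $3\eta/4$ of $\varphi$, and every point outside the 3-skeleton has exactly one preimage under it. By the area formula, its absolute Jacobian has integral $\vol(M,g)$. Finally, embed $M$ in a Euclidean space, mollify $P\circ G$, and project back to $M$. The resulting smooth maps converge to $P\circ G$ uniformly and in $W^{1,4}$, so their absolute Jacobians converge in $L^1$. We take $F$ to be one of these maps.
\end{proof}

The pseudometric $d_F$ may be much larger than the distance in $M$. As in \cite{FO}, we correct this by inserting shortcuts along finitely many curves. We do so by changing the map, in a way that adds no volume.

\begin{lemma}\label{lem:shortcut}
Suppose that $6\eta$ is smaller than the convexity radius of $M$, and let $F$ be as in Lemma~\ref{lem:volume}. Then there is a smooth map $F':N\to M$ such that $V(F')=V(F)$ and, for all $x,y\in N$,
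\begin{equation*}
d(F'(x),\varphi(x))\leq 11\eta,\qquad d_{F'}(x,y)\leq d(F'(x),F'(y))+49\eta .
\end{equation*}
\end{lemma}
\begin{proof}
The map $F$ is homotopic to $\varphi$, so it has degree one mod $2$ and is onto. Fix an integer $m\geq\diam(M)/\eta$, and put $\tau=\eta/(8m)$. Choose a finite set $S\subset N$ which is $\tau$-dense with respect to $d_F$.

Consider the pairs $(p,p')\in S\times S$ with $d(F(p),F(p'))<2\eta$. For such a pair, the open set $O=\varphi^{-1}(B(\varphi(p),5\eta))$ is homeomorphic to a ball and contains $p$ and $p'$. Its image $F(O)$ lies in the strongly convex ball $B=B(\varphi(p),6\eta)$. Choose a smoothly embedded circle $\gamma:S^1=\mathbb{R}/2\pi\mathbb{Z}\to O$ with
\begin{equation*}
d_F(\gamma(0),p)<\tau,\qquad d_F(\gamma(\pi),p')<\tau .
\end{equation*}
By general position, we may assume that the circles for different pairs are disjoint. As $O$ is orientable, they have disjoint tubular neighborhoods $S^1\times\{v\in\mathbb{R}^3\mid |v|\leq 4\}\subset O$, with coordinates $(\theta,v)$.

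Let $\beta:[0,4]\to[0,1]$ be a smooth non-decreasing function which vanishes exactly on $[0,2]$ and equals $1$ on $[3,4]$. Define $\Pi:N\to N$ by $\Pi(\theta,v)=(\theta,\beta(|v|)v)$ in the tubes, and by the identity elsewhere. Let $N_0$ be the complement in $N$ of the open tubes $\{|v|<2\}$. Then $\Pi(N_0)=N$, and $\Pi$ maps $\operatorname{int}N_0$ diffeomorphically onto the complement of the circles.

For each circle $\gamma$, let $\ell:S^1\to B$ be a smooth loop which, on $[0,\pi]$, runs monotonically along the minimizing geodesic from $F(\gamma(0))$ to $F(\gamma(\pi))$. Let $H:S^1\times[0,2]\to B$ be the geodesic homotopy from $\ell$ to $F\circ\gamma$, monotonically reparametrized so that $H(\theta,u)=\ell(\theta)$ for $u$ near $0$ and $H(\theta,u)=F(\gamma(\theta))$ for $u\geq 1$. Its tracks have length less than $12\eta$, and are constant for $\theta=0,\pi$. Put
\begin{equation*}
F'=F\circ\Pi\ \text{ on $N_0$},\qquad F'(\theta,v)=H(\theta,|v|)\ \text{ for $|v|\leq 2$}.
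\end{equation*}
The two formulas agree for $1\leq|v|\leq 2$, so $F'$ is smooth. It has rank at most two outside $N_0$, and hence $V(F')=V(F)$ by a change of variables. It equals $F$ outside the tubes and maps each tube into the corresponding $B$. This gives the first inequality.

For the second, we note that
\begin{equation}\label{eq:lift}
d_{F'}(x,y)\leq d_F(\Pi(x),\Pi(y))\qquad (x,y\in N_0).
\end{equation}
Indeed, for $x,y\in\operatorname{int}N_0$, a path from $\Pi(x)$ to $\Pi(y)$ misses the circles after a $C^1$-small perturbation, and then lifts to $N_0$. The general case follows by continuity. Also, in each tube fix $v_0$ with $|v_0|=2$, and put $a=(0,v_0)$ and $a'=(\pi,v_0)$. Going radially from $a$ to the core, along the core, and radially out to $a'$, we obtain
\begin{equation}\label{eq:shortcut}
d_{F'}(a,a')\leq d\big(F(\gamma(0)),F(\gamma(\pi))\big).
\end{equation}

Suppose first that $x,y\in N_0$ and $d(F'(x),F'(y))\leq\eta$. Choose $p,p'\in S$ within $d_F$-distance $\tau$ of $\Pi(x),\Pi(y)$, respectively. Then $d(F(p),F(p'))\leq\eta+2\tau<2\eta$, so this pair has a circle $\gamma$. The points $\Pi(a)=\gamma(0)$ and $\Pi(a')=\gamma(\pi)$ are within $d_F$-distance $2\tau$ of $\Pi(x)$ and $\Pi(y)$. Thus \eqref{eq:lift} and \eqref{eq:shortcut} give
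\begin{equation*}
d_{F'}(x,y)\leq 2\tau+\big(d(F'(x),F'(y))+4\tau\big)+2\tau=d(F'(x),F'(y))+\eta/m .
\end{equation*}
For arbitrary $x,y\in N_0$, divide a minimizing geodesic from $F'(x)$ to $F'(y)$ into $m$ equal segments. Since $F'(N_0)=M$, the division points have preimages in $N_0$. Summing the last inequality, we get $d_{F'}(x,y)\leq d(F'(x),F'(y))+\eta$. Finally, each point outside $N_0$ is joined to $N_0$ by a radial path whose image has length less than $12\eta$. Moving $x$ and $y$ along such paths changes each of $d_{F'}(x,y)$ and $d(F'(x),F'(y))$ by at most $24\eta$. The second inequality follows.
\end{proof}

\begin{proposition}\label{prop:approx}
For any $\varepsilon>0$, there is a Riemannian metric $h$ on $N$ such that $|\vol(N,h)-\vol(M,g)|<\varepsilon$ and $|d_h(x,y)-d(\varphi(x),\varphi(y))|<\varepsilon$ for all $x,y\in N$.
\end{proposition}
\begin{proof}
Take $F'$ as in Lemma~\ref{lem:shortcut}, with $71\eta<\varepsilon$. Then
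\begin{equation*}
|V(F')-\vol(M,g)|<\eta,\qquad |d_{F'}(x,y)-d(\varphi(x),\varphi(y))|\leq 71\eta .
\end{equation*}
Fix a Riemannian metric $h_0$ on $N$, and put $h=(F')^*g+\delta^2h_0$. As $\delta$ decreases to $0$, the volume of $h$ tends to $V(F')$, and $d_h$ decreases pointwise to $d_{F'}$. The latter convergence is uniform by Dini's theorem. Hence any sufficiently small $\delta>0$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $R$ be half the injectivity radius of $M$. Choose homeomorphisms $\varphi_j:N_j\to M$ and numbers $0<\varepsilon_j<R$ tending to $0$. Let $h_j$ be given by Proposition~\ref{prop:approx} for $\varphi_j$ and $\varepsilon_j$. The two convergence statements are immediate, so it remains to find $\rho$.

Let $x\in N_j$ and $0<r<R$. If $r\leq\inj(N_j,h_j)$, then $B(x,r)$ is contractible. In any case,
\begin{equation*}
B(x,r)\subset\varphi_j^{-1}\big(B(\varphi_j(x),r+\varepsilon_j)\big)\subset B(x,r+2\varepsilon_j),
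\end{equation*}
and the middle set is contractible. For $r>0$, put
\begin{equation*}
\omega(r)=\sup\{2\varepsilon_j\mid\inj(N_j,h_j)<r\},
\end{equation*}
with $\sup\emptyset=0$. Then $B(x,r)$ is null-homotopic in $B(x,r+\omega(r))$, for every $j$ and $r<R$. The function $\omega$ is bounded and non-decreasing. It tends to $0$ as $r\to0$, because $\varepsilon_j\to0$ and each injectivity radius is positive. Therefore
\begin{equation*}
\rho(r)=r+\frac1r\int_r^{2r}\omega(u)\,du,\qquad\rho(0)=0,
\end{equation*}
is a common contractibility function on $[0,R)$. The last claim of the theorem follows, since there are only countably many diffeomorphism types of closed smooth manifolds.
\end{proof}

\begin{remark}
$(1)$ Proposition~\ref{prop:regular} extends to any finitely generated group of diffeomorphisms of $\partial C$. Given a word in the generators and their inverses, use one unit of the neck for each letter. In Lemma~\ref{lem:small}, the manifold $X_3$ is then replaced by the finitely many manifolds given by words of length three. Hence one constant $K$ works for the twists by all elements of the group.\medskip\\
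$(2)$ The constant $K$ in Theorem~\ref{thm:main}.(1) comes from a fixed choice of metrics, and we do not claim that it can be taken close to $1$. In particular, our results do not decide diffeomorphism finiteness for $\rho(r)=r$, nor for 4-manifolds with injectivity radius bounded below and volume bounded above.\medskip\\
$(3)$ The proof of Theorem~\ref{thm:main}.(2) uses (R3). We do not know whether (R1) and (R2), with a volume bound, already exclude all but finitely many of the surfaces $E(2)_m$.
\end{remark}

\end{document}
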